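\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{ques}[thm]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\oR}{\overline{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
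\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\mdf}{mdf}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\MMG}{MMG}
\DeclareMathOperator{\Db}{D^b}

\begin{document}

\title[Reduction and the non-commutative Bondal--Orlov conjecture]{Reduction modulo regular sequences in higher dimensions and counterexamples to the non-commutative Bondal--Orlov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\oR$ be the quotient of a complete Gorenstein normal local domain $R$ by a regular sequence. When $\oR$ is a three-dimensional isolated singularity and one maximal modifying $\oR$-module lifts, Enomoto showed that reduction is a bijection on maximal modifying modules and that all MMAs of $R$ are derived equivalent.

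First, we extend the bijection to quotients $\oR$ of any dimension at least three that are regular in codimension two. If $\oR$ is regular in codimension three, no lifting hypothesis is needed.

Next, we show that the derived equivalence does not extend: the non-commutative Bondal--Orlov conjecture is false. There is a finite subgroup of $\SL_8(\bC)$ whose invariant ring has an NCCR that is not derived equivalent to the skew group algebra. Over $\bR$ there is a counterexample in dimension six.

Finally, combining the two results, we obtain MMAs that are not derived equivalent in every dimension at least four. This bound is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Van den Bergh conjectured that all crepant resolutions of a Gorenstein normal domain, commutative or not, are derived equivalent \cite[Conjecture 4.6]{VdB}. The case of non-commutative crepant resolutions (NCCRs) is called the \emph{non-commutative Bondal--Orlov conjecture} \cite[Conjecture 1.4]{IW1}. It is also stated for the larger class of maximal modification algebras (MMAs), as in \cite[\S1.3]{En}.

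Both forms hold in dimension at most three, by Iyama--Reiten and Iyama--Wemyss \cite{IR,IW1,IW2}. In higher dimensions, derived equivalence is known for NCCRs satisfying a depth condition \cite{IW1}, and for the MMAs of the hypersurfaces $uv=f$ by Tomonaga \cite{To}.

Enomoto \cite[\S1.3]{En} obtained another class by reduction to dimension three. Let $\oR$ be the quotient of $R$ by a regular sequence. Assume that $\oR$ is a three-dimensional isolated singularity, and that $\overline{M}^{**}$ is maximal modifying for some modifying $R$-module $M$. Enomoto proved that reduction is then a bijection on modifying and on maximal modifying modules, and that all MMAs of $R$ are derived equivalent. We ask how far each of these conclusions extends.

\subsection{Reduction for modifying modules}
\begin{setup}\label{setup}
\begin{enumerate}
\item Let $(R,\m)$ be a complete Gorenstein normal local domain.
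\item Let $I\subseteq\m$ be generated by a regular sequence $t_1,\dots,t_m$. We assume that $\oR:=R/I$ has dimension at least three and is regular in codimension two.
\end{enumerate}
\end{setup}

\begin{thm}[= Theorem \ref{reduction}]\label{A}
The map $N\mapsto\overline{N}^{**}$ is an injection $\mdf(R)\to\mdf(\oR)$ compatible with mutation. Assume moreover the following.
\begin{itemize}
\item[(H)] There is a modifying $R$-module $M\ne0$ such that $(\overline{M}^{**})_\p$ is a maximal modifying $\oR_\p$-module for every singular prime $\p$ of $\oR$ of height three.
\end{itemize}
Then the map is bijective and restricts to bijections $\MM(R)\to\MM(\oR)$ and $\MMG(R)\to\MMG(\oR)$.
\end{thm}

For $\dim\oR=3$ this is Enomoto's bijection. In any dimension, (H) holds if some $\overline{M}^{**}$ gives an NCCR. It is automatic if $\oR$ is regular in codimension three, for instance if $\oR$ is an isolated singularity of dimension at least four. Regularity in codimension two cannot be dropped, by the example in \cite[\S4.2]{En}.

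The proof uses Grothendieck's Lefschetz theory \cite{SGA2}, in the way that \v{C}esnavi\v{c}ius \cite{Ce} applied it to vector bundles whose endomorphism modules have large depth. The additional point is that the obstruction to lifting is detected in codimension three.

\subsection{Failure of derived equivalence}
Our main result disproves the non-commutative Bondal--Orlov conjecture.

\begin{thm}[= Theorems \ref{eight} and \ref{six}]\label{B}
For every $d\ge6$ there is a complete Gorenstein normal local domain of dimension $d$ with two NCCRs that are not derived equivalent. For $d\ge8$ it can be taken to be $\bC[[x_1,\dots,x_d]]^G$ with $G\subset\SL_d(\bC)$ finite.
\end{thm}

The examples for $d=6,7$ have residue field $\bR$. For $d=8$ the two NCCRs are distinguished by the Euler form on modules of finite length, which is even for one and odd for the other. Applying Theorem \ref{A} to this example determines exactly the dimensions in which the MMA form of the conjecture holds.

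\begin{thm}[= Theorem \ref{four}]\label{C}
For every $d\ge4$ there is a complete Gorenstein normal local $\bC$-algebra of dimension $d$ with two MMAs that are not derived equivalent. For $d=4$ it can be taken to be an isolated singularity with a three-dimensional isolated singularity as a hypersurface section.
\end{thm}

In particular, the module $M$ cannot be removed from the hypotheses of Enomoto's derived equivalence theorem. We do not settle the conjecture for NCCRs in dimensions four and five, and we prove nothing about the Bondal--Orlov conjecture for varieties.

To prove Theorem \ref{B}, we take an abelian quotient singularity with an involution $\sigma$. We construct a tilting complex whose endomorphism ring is a $\sigma$-invariant NCCR, although the complex itself is not $\sigma$-invariant. Then we pass to the quotient by $\sigma$. The complex is obtained by silting reduction \cite{IY} from two spherical twists \cite{ST,AL} of a Brauer graph algebra. The choice of this algebra was suggested by the three-dimensional endotrivial modules of the dihedral group of order eight \cite{CT}. Related lifting problems for cluster tilting objects are studied in \cite{IY,HI}.

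\subsection*{Conventions}
Modules are finitely generated, and CM means maximal Cohen--Macaulay. We write $\overline{N}:=N/IN$, and $\overline{N}^{**}$ for its reflexive hull over $\oR$. For a ring $B$, we denote by $\fl B$ the category of modules of finite length and by $\per B$ that of perfect complexes. Paths are composed from right to left.

\section{Preliminaries}

\subsection{Modifying modules}
Let $R$ be a Gorenstein normal local domain. A reflexive module $M$ is \emph{modifying} if $\End_R(M)$ is CM. It is \emph{maximal modifying} (MM) if, moreover, every reflexive $N$ with $M\oplus N$ modifying lies in $\add M$; then $\End_R(M)$ is an \emph{MMA}. A modifying module $M\neq0$ \emph{gives an NCCR} if $\End_R(M)$ has finite global dimension.

For $R$ complete, $\mdf(R)$, $\MM(R)$ and $\MMG(R)$ denote the sets of isomorphism classes of basic modifying modules, basic MM modules and basic MM generators. The right mutation of $M$ at a summand $M'\ne 0$ is the sum of $M'$ and the kernel of a right $\add M'$-approximation of $M$. Left mutation is defined dually.

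\begin{prop}\label{known}
\begin{enumerate}
\item \cite[Theorem 4.4]{AG} A modifying module over a regular local ring is free.
\item \cite[Proposition 4.5]{IW2} A module giving an NCCR is MM.
\item \cite[Theorem 4.12]{IW2} If $\dim R=3$, $M$ is MM and $N$ is modifying, then $\Hom_R(M,N)$ has projective dimension at most one over $\End_R(M)$.
\end{enumerate}
\end{prop}

\subsection{Silting complexes}
A subcategory $\mathcal M$ of a triangulated category $\cT$ is \emph{silting} if $\thick\mathcal M=\cT$ and $\Hom(\mathcal M,\mathcal M[r])=0$ for $r>0$. It is \emph{tilting} if the vanishing holds for all $r\ne0$. Silting and tilting complexes are considered up to additive closure.

\begin{prop}[{\cite[Theorems 3.1 and 3.7]{IY}}]\label{IY}
Let $\cP=\add\cP$ be a functorially finite subcategory of $\cT$ contained in a silting subcategory. Put
\[\cZ:=\{Z\in\cT\mid\Hom(Z,\cP[r])=0=\Hom(\cP,Z[r])\text{ for all }r>0\}.\]
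The quotient functor induces an equivalence $\cZ/[\cP]\simeq\cT/\thick\cP$, and a bijection from the silting subcategories of $\cT$ containing $\cP$ to the silting subcategories of $\cT/\thick\cP$.
\end{prop}

\begin{prop}[{\cite[Theorem A]{Gn}}]\label{Gn}
Let $B$ be a module-finite algebra over a complete local ring $(R,\m)$. Let $I\subseteq\m$ be generated by a sequence that is regular on $R$ and on $B$. Then $P\mapsto P/IP$ is a bijection from silting complexes over $B$ to silting complexes over $B/IB$.
\end{prop}

\subsection{Euler forms}
Let $k$ be $\bR$ or $\bC$, and let $(R,\m)$ be a complete local $k$-algebra with residue field $k$. For a module-finite $R$-algebra $B$, put $B_\bC:=B\otimes_k\bC$. Let $x\mapsto x^\dagger$ be the action of $\operatorname{Gal}(\bC/k)$ on $K_0(\fl B_\bC)$; it is the identity if $k=\bC$. Consider the matrix
\[\bfP_B(q):=\Big(\sum_{r\ge0}\dim_\bC\Ext^r_{B_\bC}(L,L')\,q^r\Big)_{L,L'},\]
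indexed by the simple $B_\bC$-modules. Its coefficients are multiplicities in minimal projective resolutions, and $B_\bC=B\otimes_\bZ\bZ[\sqrt{-1}]$ if $k=\bR$. Hence $\bfP_B$, with the involution $\dagger$ of its index set, depends only on the Morita class of the ring $B$.

If $B$ has finite global dimension, then $\bfP_B(-1)$ is the matrix of the Euler form $\chi=\sum_r(-1)^r\dim\Ext^r$ on $K_0(\fl B_\bC)$.

\begin{dfn}
An algebra $B$ of finite global dimension is \emph{even} if $\chi$ is symmetric and $\chi(x,x^\dagger)$ is even for all $x\in K_0(\fl B_\bC)$.
\end{dfn}

When $\chi$ is symmetric, it suffices to test the second condition on simple modules.

\begin{prop}\label{invariant}
Let $B$ and $B'$ have finite global dimension, with $B$ even and $B'$ not even.
\begin{enumerate}
\item For each $m\ge0$, the rings $B[[s_1,\dots,s_m]]$ and $B'[[s_1,\dots,s_m]]$ are not derived equivalent.
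\item If $I$ is generated by $t_1,\dots,t_m\in\m^2$, and this sequence is regular on $R$, $B$ and $B'$, then $B/IB$ and $B'/IB'$ are not derived equivalent.
\end{enumerate}
\end{prop}
\begin{proof}
If $P$ is a tilting complex over $B$, then $B'':=\End(P)$ is $R$-linearly derived equivalent to $B$, so it is even. In each case we assume a derived equivalence and find such a $P$ with $\bfP_{B''}=\bfP_{B'}$, which is a contradiction. By Rickard's theorem \cite{Ri}, a derived equivalence presents the second ring as the endomorphism ring of a tilting complex over the first.

(1) By Proposition \ref{Gn}, every silting complex over $B[[s]]$ has the form $P[[s]]$. If it is tilting, so is $P$. Thus $B'[[s]]$ is Morita equivalent to $B''[[s]]$. Now use $\bfP_{B'[[s]]}=(1+q)^m\bfP_{B'}$ and the same formula for $B''$.

(2) By Proposition \ref{Gn}, the tilting complex over $B/IB$ lifts to a silting complex $P$ over $B$. The tensor product of $\RHom(P,P)$ with the Koszul complex on $t_1,\dots,t_m$ has cohomology only in degree zero. By Nakayama's lemma, $P$ is tilting, the sequence is regular on $B''$, and $B''/IB''$ is Morita equivalent to $B'/IB'$.

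It remains to show that $\bfP_{C/tC}=\bfP_C/(1-q^2)$ whenever $t\in\m^2$ is regular on a module-finite algebra $C$. This is Shamash's formula \cite{Sh}; we recall the argument, which does not need $C$ to be commutative. Write $t=\sum a_ib_i$ with $a_i,b_i\in\m$, and let $F$ be the minimal projective resolution of a simple module $L$. The $b_i$ annihilate $L$. So there are higher homotopies $h_\nu$ on $F$, indexed by multi-indices $\nu$, such that $h_0$ is the differential and $(\sum_\nu h_\nu T^\nu)^2=\sum b_iT_i$ \cite[\S7]{Ei}. Substituting $T_i=a_iT$ gives higher homotopies for $t$ which, apart from $h_0$, have image in $\m F$. The resolution of $L$ over $C/tC$ built from them has underlying module $\bigoplus_{r\ge0}(F/tF)[2r]$, and it is minimal.
\end{proof}

\section{Reduction for modifying modules}
\begin{setup}
We keep Setup \ref{setup}. Let $U\subseteq\Spec\oR$ be the regular locus and $Z$ its complement, which has codimension at least three. Let $\widehat U$ be the formal completion of $\Spec R$ along $U$.
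\end{setup}

\subsection{A Lefschetz lemma}
Call a reflexive $R$-module \emph{$U$-free} if it is free at every point of $U$. The ring $R$ is regular at these points, so modifying modules are $U$-free by Proposition \ref{known}(1).

If $F$ is $U$-free, its completion $\widehat F$ is a vector bundle on $\widehat U$, and $\overline F^{**}=H^0(U,\overline F)$. If $F$ and $F'$ are $U$-free, so is $\Hom_R(F,F')$, and
\begin{equation}\label{hom}
\overline{\Hom_R(F,F')}^{**}\cong\Hom_{\oR}(\overline F^{**},\overline{F'}^{**}).
\end{equation}
For a CM $\oR$-module $C$ we have $H^1(U,C)=H^2_Z(C)=0$.

\begin{lem}\label{lefschetz}
\begin{enumerate}
\item If $F$ is reflexive, then $F=H^0(\widehat U,\widehat F)$.
\item A $U$-free module $F$ is CM if and only if $\overline F^{**}$ is CM. In this case $\overline F=\overline F^{**}$.
\item Every vector bundle $\cF$ on $\widehat U$ is the completion of a $U$-free module.
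\end{enumerate}
\end{lem}
\begin{proof}
(1) Each $R/I^n$ is Cohen--Macaulay, so it equals its sections over $U$. This proves the claim for $F=R$. Every reflexive module is the kernel of a map between free modules, so the general case follows.

(2) If $F$ is CM, then so is $\overline F$. Conversely, suppose that $C:=\overline F^{**}$ is CM, and filter $F$ by the submodules $H^0(\widehat U,I^n\widehat F)$. Since $H^1(U,C)=0$, the associated graded module is $C[X_1,\dots,X_m]$, with $X_i$ the symbol of $t_i$. It is generated in degree zero and the filtration is complete, so the filtration is the $I$-adic one. Hence $\overline F=C$, and $t_1,\dots,t_m$ is regular on $F$. Thus $F$ is CM.

(3) We follow \cite[IX, X]{SGA2}. By the finiteness theorem \cite[VIII, 2.3]{SGA2}, $H^1(U,\cF/I\cF)$ is finitely generated. The images of the connecting maps
\[\delta_n:H^0(U,\cF/I^n\cF)\to H^1(U,I^n\cF/I^{n+1}\cF)\]
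form a graded submodule of the noetherian module $H^1(U,\cF/I\cF)[X_1,\dots,X_m]$. Let it be generated in degrees at most $c$. For $n>c$, any section of $\cF/I^n\cF$ can then be changed by a section of $I^{n-c}\cF/I^n\cF$ so that $\delta_n$ kills it. These changes converge. Hence every section of $\cF/I^{c+1}\cF$ agrees modulo $I$ with a section of $\cF$.

As $U$ is quasi-affine, it follows that finitely many global sections generate $\cF$. The same holds for the kernel of the resulting surjection. By (1), $\cF$ is therefore the completion of the cokernel of a matrix over $R$. This cokernel is free at the points of $U$, and we take its reflexive hull.
\end{proof}

\subsection{Reduction theorem}
\begin{thm}\label{reduction}
\begin{enumerate}
\item The map $\overline{(-)}^{**}:\mdf(R)\to\mdf(\oR)$ is injective and compatible with mutation. Moreover, $\End_{\oR}(\overline N^{**})\cong\End_R(N)/I\End_R(N)$ for $N\in\mdf(R)$.
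\item Under \textup{(H)} it is bijective, and it restricts to bijections $\MM(R)\to\MM(\oR)$ and $\MMG(R)\to\MMG(\oR)$.
\end{enumerate}
\end{thm}
\begin{proof}
\step{Step 1: injectivity.}
By \eqref{hom} and Lemma \ref{lefschetz}(2), we have:
\begin{itemize}
\item[$(*)$] A $U$-free module $N$ is modifying if and only if $\overline N^{**}$ is, and then $\End_{\oR}(\overline N^{**})=\overline{\End_R(N)}$.
\end{itemize}
Since idempotents and units lift modulo $I$, reduction matches the indecomposable summands of $N$ with those of $\overline N^{**}$. If $N,N'$ are modifying and $\overline N^{**}\cong\overline{N'}^{**}$, then $N\oplus N'$ is modifying by $(*)$. So the isomorphism lifts.

By $(*)$, a right approximation of $N$ by a nonzero summand reduces to a right approximation. It is a surjection of free modules at the points of $U$, so its kernel commutes with $\overline{(-)}^{**}$. This and its dual give the compatibility with mutation.

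\step{Step 2: the obstruction to lifting is detected at primes of height three.}
Let $N_0$ be a modifying $\oR$-module and $C:=\End_{\oR}(N_0)$. Then $\cN_0:=N_0|_U$ is a vector bundle. Suppose that it has been lifted to a vector bundle $\cN_{n-1}$ modulo $I^n$. The obstruction to lifting it modulo $I^{n+1}$ lies in $H^2(U,C)\otimes I^n/I^{n+1}$, and $I^n/I^{n+1}$ is free. Since $C$ is CM, its Cousin complex gives an injection
\[H^2(U,C)=H^3_Z(C)\hookrightarrow\bigoplus_{\p\in Z,\ \operatorname{ht}\p=3}H^3_\p(C_\p)=\bigoplus_\p H^2(U_\p,C_\p),\]
where $U_\p$ is the punctured spectrum of $\oR_\p$. So it suffices to lift $\cN_{n-1}$ over each $U_\p$. As $H^1(U_\p,C_\p)=0$, lifts of $\cN_0|_{U_\p}$ to any given order are unique up to isomorphism. Thus it suffices to find one lift of $\cN_0|_{U_\p}$ modulo $I^{n+1}$.

\step{Step 3: surjectivity.}
By (H) and Proposition \ref{known}(3), there are $M_0,M_1\in\add(\overline M^{**})_\p$ and a sequence $0\to M_1\to M_0\to(N_0)_\p\to0$ that becomes exact under $\Hom((\overline M^{**})_\p,-)$. On $U_\p$ it is an exact sequence of vector bundles.

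By $(*)$, the localization of $\End_R(M)/I^{n+1}\End_R(M)$ at $\p$ maps onto $\End(\overline M^{**})_\p$ with nilpotent kernel. Hence the idempotents defining $M_0$ and $M_1$ lift modulo $I^{n+1}$, and so does the map $M_1\to M_0$. On $U_\p$ the cokernel of the lifted map is the required vector bundle.

We obtain a vector bundle $\varprojlim\cN_n$ on $\widehat U$. By Lemma \ref{lefschetz}(3), it is the completion of a $U$-free module $N$. Then $\overline N^{**}\cong N_0$, and $N$ is modifying by $(*)$.

Finally, by $(*)$ and Step 1, the bijection preserves the relation $N'\in\add N$ in both directions, and it sends $R$ to $\oR$. So it matches MM modules and MM generators.
\end{proof}

\section{Construction of an equivariant NCCR}
From now on, \emph{monomial} means squarefree monomial.

\begin{setup}\label{setup2}
\begin{enumerate}
\item Let $X$ be a finite abelian group with an automorphism $\sigma$ of order two. Let $\cV$ be a finite set of variables with a fixed-point-free involution $\sigma$. Let $\deg:\cV\to X$ be $\sigma$-equivariant. We assume that the degrees generate $X$ and have sum zero. A \emph{transversal} is a monomial containing exactly one variable from each $\sigma$-orbit.
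\item Let $H:=\Hom(X,\bC^\times)$ act diagonally on $S:=\bC[[\cV]]$. Put $R_0:=S^H$ and $\Lambda:=S\rtimes H$. Since $H$ acts with determinant one, $R_0$ is Gorenstein and $\Lambda\cong\End_{R_0}(S)$ is an NCCR.
\item Let $\sigma$ act on $S$ by permuting the variables. On the coefficients it acts either trivially or by complex conjugation.
\item Let $n\ge2$, and let $a_j\in X$ for $j\in\bZ/n$. Put $a_{j'}:=\sigma a_j$. We assume that these $2n$ elements are distinct and nonzero, and we denote their set by $\Sigma$.
\item Let $\alpha_j$ and $\beta_j$ be monomials of degrees $a_{j+1}-a_j$ and $a_{j'}-a_{j+1}$. Put $\alpha_{j'}:=\sigma\alpha_j$ and $\beta_{j'}:=\sigma\beta_j$. We assume:
\begin{enumerate}
\item $\alpha_j\beta_j$ is a transversal;
\item $\alpha_j$ and $\alpha_{j+1}$ share a variable, and so do $\beta_j$ and $\beta_{(j+1)'}$;
\item for each $a\in\Sigma$, at most eight monomials $m$ satisfy $a+\deg m\in\Sigma$.
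\end{enumerate}
\end{enumerate}
\end{setup}

The letter $j$ runs over $\bZ/n$, and $i$ runs over all $2n$ indices $j$ and $j'$.

We identify $\Lambda$-modules with $X$-graded $S$-modules. For $\psi\in X$, let $P_\psi$ be free of rank one with generator in degree $-\psi$, and let $L_\psi$ be its simple top. By the Koszul complex, $\Ext^*_\Lambda(L_\phi,L_\psi)$ has a basis indexed by the monomials of degree $\phi-\psi$. Passing to complementary monomials shows that $\chi$ is symmetric.

The aim of this section is the following result.

\begin{thm}\label{construction}
There is a $\sigma$-equivariant $R_0$-module $N$ giving an NCCR $\Lambda':=\End_{R_0}(N)$, together with an $R_0$-linear derived equivalence between $\Lambda$ and $\Lambda'$, with the following property. Let $\sigma'$ be the involution of $K_0(\fl\Lambda)$ that corresponds to the action of $\sigma$ on $K_0(\fl\Lambda')$. Then, for all $x\in K_0(\fl\Lambda)$,
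\[\chi(\sigma'x,x)\equiv\chi(\sigma x,x)+\sum_{a\in\Sigma}\chi(x,L_a)\pmod2.\]
\end{thm}

\subsection{A Brauer graph algebra}
Let $\Lambda^!$ be the algebra with vertex set $X$ in which $e_\phi\Lambda^!e_\psi$ has as basis the monomials of degree $\phi-\psi$, multiplied as in the exterior algebra. We grade it by the number of variables. Put
\[E:=e_\Sigma\Lambda^!e_\Sigma,\qquad e_\Sigma:=\sum_{a\in\Sigma}e_a.\]
We write $i$ for the vertex $a_i$. Let $Q_i:=Ee_i$, and let $k_i$ be its simple top. For each $j$ there is a cycle
\[C_j:\qquad j\xrightarrow{\ \alpha_j\ }j+1\xrightarrow{\ \beta_j\ }j'\xrightarrow{\ \alpha_{j'}\ }(j+1)'\xrightarrow{\ \beta_{j'}\ }j.\]
The vertices $j$ and $j'$ lie on $C_j$ and on $C_{j-1}$.

\begin{lem}\label{basis}
The module $Q_i$ has a basis consisting of $e_i$, the product $\omega_i$ of all variables, and the paths of lengths $1,2,3$ starting at $i$ along the two cycles through $i$. Consecutive arrows from different cycles have product zero. The algebra $E$ is self-injective, and $\omega_i$ spans the socle of $Q_i$.
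\end{lem}
\begin{proof}
By (a), each full cycle is $\pm\omega_i$. By (b), the mixed products vanish. The paths of lengths $1,2,3$ from $j$ along $C_j$ contain a variable of $\alpha_{j-1}$, and those along $C_{j-1}$ do not. So the eight listed elements are distinct monomials, and they form a basis by (c). The case of $j'$ is symmetric. Complementary monomials give a nondegenerate associative pairing on $E$, which proves the last sentence.
\end{proof}

Put $e:=\sum_je_j$, and let $A\subseteq eEe$ be the subalgebra spanned by the $e_j$ and the $\alpha_j$. Let $p$ run over the paths of lengths $0,\dots,3$ along $C_j$ starting at $j+1$, for all $j$. By Lemma \ref{basis}, the elements $p$ and $p\alpha_j$ form a basis of $Ee$. Hence $Ee$ is a projective right $A$-module. Similarly, $eE$ is a projective left $A$-module. Define
\[\Theta:\Db(\gr E)\to\Db(\gr E),\qquad\Theta(Y):=\Cone(Ee\otimes_AeY\to Y),\]
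where $\gr E$ is the category of finite-dimensional graded left modules.

\begin{lem}\label{twist}
The functor $\Theta$ is an autoequivalence. Up to grading shift,
\[\Theta k_{j'}\cong k_{j'},\qquad\Theta k_j\cong W_j[1],\]
where $W_j$ is the uniserial module with composition factors $k_{(j-1)'},k_{j'},k_{j-1}$ from the top, linked by $\alpha_{(j-1)'}$ and $\beta_{(j-1)'}$.
\end{lem}
\begin{proof}
We suppress grading shifts. The first formula holds because $ek_{j'}=0$. The module $Ee\otimes_Ak_j$ has as basis the paths of lengths $0,\dots,3$ from $j$ along $C_{j-1}$. Its radical is $W_j$, which gives the second formula.

\step{Step 1: $\Theta$ is fully faithful on the $Q_j$.}
Let $\gamma_j:j\to j-1$ be the path of length three along $C_{j-1}$. Then $eQ_j=Ae_j\oplus A\gamma_j$ with $A\gamma_j\cong Ae_{j-1}$. Hence $\Theta Q_j\cong Q_{j-1}[1]$.

Thus $\Theta(Ee)=K[1]$, where $K$ is the kernel of $Ee\otimes_AeEe\to Ee$, and $K\cong Ee$ as a left module. The map $\End(Ee)\to\End(K)$ is given by the right action of $eEe$. Its source and target have the same dimension, so it suffices to show that it is injective. Every nonzero ideal of $eEe$ contains some $\omega_j$. The element $\kappa:=\gamma_j\otimes e_j-e_{j-1}\otimes\gamma_j$ lies in $K$, and
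\[\kappa\omega_j=\pm\gamma_j\otimes\alpha_{j-1}\gamma_j=\pm\omega_{j-1}\otimes\gamma_j\neq0.\]
So the map is injective.

\step{Step 2: $\Theta$ is an equivalence.}
The bimodule $Ee\otimes_AeE$ is projective on both sides and $E$ is self-injective, so $\Theta$ has both adjoints. The $Q_j$ and the $k_{j'}$ form a spanning class. Indeed, a nonzero complex orthogonal to all $Q_j$, on either side, has only composition factors $k_{j'}$ in its cohomology. It therefore has nonzero morphisms to and from shifts of these simple modules.

The natural map $\mathrm{id}\to\Theta$ is invertible on the $k_{j'}$. There are no morphisms of any degree between $Q_j$ and $k_{l'}$ in either direction, before or after applying $\Theta$. With Step 1, this shows that $\Theta$ is fully faithful on a spanning class. So it is fully faithful \cite[Proposition 1.49]{Hu}. Its image contains all $k_{j'}$ and $W_j$, hence all simple modules.
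\end{proof}

\subsection{Proof of Theorem \ref{construction}}
\begin{proof}
\step{Step 1: silting reduction.}
Let $\cD$ be the bounded derived category of $(\bZ\times X)$-graded $\bC[\cV]$-modules, with grading shift $(r)$. We use $P_\psi$ and $L_\psi$ also for the graded versions of these modules. The $P_\psi(r)$ form a silting subcategory of $\cD$. Put
\[\cP:=\add\{P_\psi(r)\mid\psi\notin\Sigma,\ r\in\bZ\}.\]
It is functorially finite, since the graded Hom modules in $\cD$ are finite over $\bC[\cV]^H$.

The BGG correspondence \cite[Theorem 2.12.6]{BGS} is an equivalence $\cD\simeq\Db(\gr\Lambda^!)$ commuting with $\sigma$. Up to shifts, it sends $P_\psi$ to the simple module at $\psi$, and $L_\psi$ to $\Lambda^!e_\psi$. It takes $(1)$ to a composite of a grading shift and a cohomological shift. Multiplication by $e_\Sigma$ is a Serre quotient functor. So by \cite[Theorem 3.2]{Mi} we get a functor
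\[\pi:\cD\to\Db(\gr E)\]
that induces an equivalence from $\cD/\thick\cP$. Up to shifts, $\pi P_{a_i}\cong k_i$ and $\pi L_{a_i}\cong Q_i$.

Put $\Theta':=\sigma\Theta\sigma$ and $Y_i:=\Theta\Theta'(\pi P_{a_i})$. By Proposition \ref{IY} and Lemma \ref{twist}, the $Y_i(r)$ form a silting subcategory of $\Db(\gr E)$. Since $\Theta'$ fixes $k_j$, we have
\[Y_j\cong\Theta(\pi P_{a_j}),\qquad Y_{j'}\cong\Theta(\sigma Y_j).\]
Thus $Y_j$ is a shift of $W_j$. The $A$-module $e(\sigma W_j)$ has the factors $k_{j-1}$ and $k_j$, linked by $\alpha_{j-1}$. So it is the projective module $Ae_{j-1}$, and the definition of $\Theta$ gives a triangle
\begin{equation}\label{tri}
\pi L\to\sigma Y_j\to Y_{j'}\to\pi L[1],\qquad\text{with $L$ a shift of $L_{a_{j-1}}$.}
\end{equation}

\step{Step 2: a tilting complex over $\Lambda$.}
Let $\cZ\subseteq\cD$ be as in Proposition \ref{IY}. Choose $\tY_j\in\cZ$ with $\pi\tY_j\cong Y_j$. There are no morphisms of any degree between $L$ and $\cP$, in either direction. Hence the first map of \eqref{tri} lifts to $\cD$, and we define $\tY_{j'}$ by the triangle
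\begin{equation}\label{tri2}
L\to\sigma\tY_j\to\tY_{j'}\to L[1].
\end{equation}
Then $\tY_{j'}\in\cZ$ and $\pi\tY_{j'}\cong Y_{j'}$. By Proposition \ref{IY}, $\cP$ and the $\tY_i(r)$ together form a silting subcategory of $\cD$. Forget the $\bZ$-grading and complete. We obtain a silting complex over $\Lambda$,
\[\tY:=\bigoplus_{\psi\notin\Sigma}P_\psi\oplus\bigoplus_i\tY_i.\]

The order $\Lambda$ is symmetric \cite[Proposition 2.4]{IR}. So $\Gamma:=\RHom_\Lambda(\tY,\tY)$ satisfies $\Gamma\cong\RHom_{R_0}(\Gamma,R_0)$. The left side lies in degrees $\le0$, and hence the right side lies in degrees $\ge0$. Therefore $\tY$ is tilting and $\End(\tY)$ is CM. Being derived equivalent to $\Lambda$, the ring $\End(\tY)$ has finite global dimension.

\step{Step 3: the module $N$.}
Put $N:=\tY^H=\RHom_\Lambda(P_0,\tY)$. Since $0\notin\Sigma$, this is a summand of $\End(\tY)$, hence a CM $R_0$-module. At primes of height at most one, $P_0$ is a progenerator of $\Lambda$. So the map of reflexive modules $\End(\tY)\to\End_{R_0}(N)$ is bijective in codimension one, and hence bijective. Thus $N$ gives an NCCR $\Lambda'\cong\End(\tY)$.

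Put $N_i:=\tY_i^H$. As $L^H=0$, the triangle \eqref{tri2} gives $N_{j'}\cong\sigma N_j$. Therefore
\[N\cong\bigoplus_{\psi\notin\Sigma}P_\psi^H\oplus\bigoplus_j(N_j\oplus\sigma N_j)\]
is $\sigma$-equivariant.

\step{Step 4: the Euler form.}
We compute modulo $2$, so shifts do not matter. The classes $[P_\psi]$ for $\psi\notin\Sigma$ and the $[\tY_i]$ form a basis of $K_0(\per\Lambda)$, because $\Theta\Theta'$ is invertible. The action of $\sigma$ on $\Lambda'$ induces $\sigma'$ on this group too, compatibly with the map from $K_0(\fl\Lambda)$. By Step 3, $\sigma'$ agrees with $\sigma$ on these $[P_\psi]$, and it exchanges $[\tY_j]$ and $[\tY_{j'}]$. From \eqref{tri2} and its image under $\sigma$, we get
\begin{equation}\label{diff}
(\sigma'-\sigma)[\tY_j]=[L_{a_{j-1}}],\qquad(\sigma'-\sigma)[\tY_{j'}]=[L_{a_{(j-1)'}}].
\end{equation}
By Lemma \ref{basis}, $[Q_{j-1}]=k_j+k_{j'}+k_{j-2}+k_{(j-2)'}$. Hence Lemma \ref{twist} and \eqref{tri} give
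\begin{equation}\label{classes}
\begin{split}
[Y_j]&=k_{j-1}+k_{(j-1)'}+k_{j'},\\
[Y_{j'}]&=k_{j-1}+k_{(j-1)'}+k_{j'}+k_{j-2}+k_{(j-2)'}.
\end{split}
\end{equation}

Let $x\in K_0(\fl\Lambda)$, and let $\xi_i$ be the coefficient of $[\tY_i]$ in its image in $K_0(\per\Lambda)$. The number $x_i:=\chi(x,L_{a_i})$ is the coefficient of $[P_{a_i}]$ in the standard basis. So it is the coefficient of $k_i$ in $\sum_l\xi_l[Y_l]$. By \eqref{classes},
\[x_{j-1}=\xi_j+\xi_{j'}+\xi_{(j+1)'},\qquad x_{(j-1)'}=\xi_j+\xi_{j-1}+\xi_{j'}+\xi_{(j-1)'}+\xi_{(j+1)'}.\]
By \eqref{diff},
\[\chi(\sigma'x,x)-\chi(\sigma x,x)=\sum_j\big(\xi_jx_{j-1}+\xi_{j'}x_{(j-1)'}\big).\]
After substitution, each of the sums $\sum_j\xi_j\xi_{j'}$, $\sum_j\xi_j\xi_{(j+1)'}$ and $\sum_j\xi_{j'}\xi_{(j+1)'}$ occurs twice. What remains is $\sum_i\xi_i^2=\sum_i\xi_i$. Each class in \eqref{classes} has an odd number of terms, so this equals $\sum_ix_i$.
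\end{proof}

\section{Examples and problems}
We now give two instances of Setup \ref{setup2}. In both, $X$ is the direct sum of cyclic groups with the following generators:
\begin{itemize}
\item $f$ and $f'$ of order $2$, exchanged by $\sigma$;
\item $\lambda$ and $\mu$ of order $17$, with $\sigma\lambda=\lambda$ and $\sigma\mu=-\mu$;
\item in the second example only, $\eta$ of order $2$, with $\sigma\eta=\eta$.
\end{itemize}
Put $\varepsilon:=f+f'$. A prime on a variable denotes its image under $\sigma$. In both examples there are variables $u,v$ with
\begin{equation}\label{flip}
\deg u-\deg u'=\deg v-\deg v'=\varepsilon.
\end{equation}

\begin{lem}\label{parity}
Under \eqref{flip}, $\chi(x,x)$ and $\chi(\sigma x,x)$ are even for all $x\in K_0(\fl\Lambda)$.
\end{lem}
\begin{proof}
Both bilinear forms are symmetric, so we may take $x=L_\psi$. Monomials of degree zero are paired by taking complements. On monomials of degree $\sigma\psi-\psi$, consider the involution sending $m$ to the complement of $\sigma m$. Its fixed points are the transversals of that degree. By \eqref{flip}, these are paired by exchanging $u\leftrightarrow u'$ and $v\leftrightarrow v'$ simultaneously.
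\end{proof}

Put $R:=R_0^\sigma$. In both examples $R$ is a complete Gorenstein normal local domain, and $R\to R_0$ is \'etale in codimension one. Let $N$ be as in Theorem \ref{construction}. Comparing reflexive modules in codimension one gives
\[B:=\End_R(S)\cong\Lambda\rtimes\langle\sigma\rangle,\qquad B':=\End_R(N)\cong\Lambda'\rtimes\langle\sigma\rangle.\]
These algebras are CM and have finite global dimension, so they are NCCRs of $R$. For descent of NCCRs in general, see Hirano \cite{Hi}.

\subsection{A quotient singularity of dimension eight}\label{ex8}
Let $\cV=\{u,u',v,v',w,w',z,z'\}$, let $\sigma$ be $\bC$-linear, and put
\[\deg u=f+\lambda,\quad\deg v=f+3\lambda,\quad\deg w=\varepsilon-\lambda+\mu,\quad\deg z=\varepsilon-3\lambda+3\mu.\]
Take $n=2$ and
\[\begin{array}{c|ccc}
j&a_j&\alpha_j&\beta_j\\\hline
0&-2\mu&uw&vz\\
1&f'-\mu&uw'&v'z
\end{array}\]
The degrees of $\alpha_j,\beta_j$ and conditions (a) and (b) can be read from the table.

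We check (c). The $\lambda$-coefficient of a monomial is $r+3s$ with $|r|,|s|\le2$, and it vanishes modulo $17$ only if $r=s=0$. In that case the monomial is $m_1m_2$ with
\[m_1\in\{1,\ uu'ww';\ \ uw,\ u'w;\ \ uw',\ u'w'\},\qquad m_2\in\{1,\ vv'zz';\ \ vz,\ v'z;\ \ vz',\ v'z'\}.\]
The $\mu$-coefficient of $m_1m_2$ determines which of the three listed pairs contains $m_1$, and which contains $m_2$. Within a pair the two degrees differ by $\varepsilon$. So each degree with zero $\lambda$-coefficient is attained by at most two monomials. The four elements of $\Sigma$ have zero $\lambda$-coefficient, and (c) follows.

The involution $\sigma$ is a product of four transpositions. Hence $G:=H\rtimes\langle\sigma\rangle$ is a subgroup of $\SL_8(\bC)$, with $R=S^G$ and $B=S\rtimes G$.

\begin{thm}\label{eight}
The NCCR $B$ is even and the NCCR $B'$ is not. Hence, for every $m\ge0$, the NCCRs $B[[s_1,\dots,s_m]]$ and $B'[[s_1,\dots,s_m]]$ of the quotient singularity $R[[s_1,\dots,s_m]]$ are not derived equivalent.
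\end{thm}
\begin{proof}
\step{Step 1: $B$ is even.}
Let $V$ be the span of $\cV$. The Euler form of $B$ is symmetric. For an irreducible representation $\rho$ of $G$,
\[\chi(\rho,\rho)=\sum_r(-1)^r\dim\Hom_G(\textstyle\bigwedge^rV\otimes\rho,\rho).\]
For $\nu\in\{0,1,2\}^4$, let $V_\nu\subseteq\bigwedge V$ be spanned by the monomials with $\nu_l$ variables from the $l$-th $\sigma$-orbit. This is a subrepresentation, dual to $V_{(2,2,2,2)-\nu}$. Dual representations contribute equally to $\chi(\rho,\rho)$. So modulo $2$ only the span $V_{(1,1,1,1)}$ of the transversals contributes.

This span is induced from the $H$-module spanned by the transversals containing $w$. By \eqref{flip}, that $H$-module is a sum of two isomorphic modules, spanned by those containing $u$ and by those containing $u'$. Hence $\chi(\rho,\rho)$ is even.

\step{Step 2: $B'$ is not even.}
Put $\psi:=a_0+8\lambda$ and $x:=[L_\psi]$. The only monomial with $\lambda$-coefficient $8$ is $uu'vv'$, and its degree is $8\lambda$. Hence $\sum_{a\in\Sigma}\chi(x,L_a)=1$. By Theorem \ref{construction} and Lemma \ref{parity}, $\chi(\sigma'x,x)$ is odd and $\chi(x,x)$ is even. Regard $x$ as a class over $\Lambda'$ and induce it to $B'$. Then
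\[\chi_{B'}(\Ind x,\Ind x)=\chi(x,x)+\chi(x,\sigma'x)\]
is odd.

The last assertion follows from Proposition \ref{invariant}(1).
\end{proof}

\subsection{A real singularity of dimension six}
Let $\cV=\{u,u',v,v',w,w'\}$, and let $\sigma$ act on coefficients by complex conjugation. Then $R$ has residue field $\bR$, and $R\otimes_\bR\bC=R_0$. Put
\[\deg u=f+\lambda,\qquad\deg v=f+\eta+\lambda,\qquad\deg w=\eta-2\lambda+2\mu.\]
Take $n=4$ and
\[\begin{array}{c|ccc}
j&a_j&\alpha_j&\beta_j\\\hline
0&-\mu&uw&v\\
1&f+\eta-\lambda+\mu&u&v'w'\\
2&\eta+\mu&uw'&v\\
3&f-\lambda-\mu&u&v'w
\end{array}\]
Again the degrees and conditions (a) and (b) can be read from the table.

For (c), split $\Sigma$ into two layers of four elements, according to the $\lambda$-coefficient. The monomials with $\lambda$-coefficient zero have degree $0$ or a degree in $\{0,\varepsilon,\varepsilon+\eta\}\pm2\mu$, and each of these degrees occurs twice. For $a\in\Sigma$, the two elements of its layer other than $a$ and $\sigma a$ differ from $a$ by elements of $\{\eta,\ \varepsilon+\eta,\ \eta\pm2\mu\}$, which is disjoint from that list. So at most four monomials lead from $a$ into its own layer. The twelve monomials with $\lambda$-coefficient $1$ have distinct degrees, and so do their complements. So at most four lead into the other layer.

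\begin{thm}\label{six}
The NCCR $B$ is even and the NCCR $B'$ is not. Hence, for every $m\ge0$, the ring $R[[s_1,\dots,s_m]]$ of dimension $6+m$ has two NCCRs that are not derived equivalent.
\end{thm}
\begin{proof}
We have $B_\bC\cong\End_{R_0}(S\oplus\sigma S)$ and $B'_\bC\cong\End_{R_0}(N\oplus\sigma N)$. These are Morita equivalent to $\Lambda$ and $\Lambda'$, with $\dagger$ acting as $\sigma$. So $B$ is even by Lemma \ref{parity}.

Put $\psi:=a_0+4\lambda$ and $x:=[L_\psi]$. No monomial has $\lambda$-coefficient $5$. The only one with $\lambda$-coefficient $4$ is $uu'vv'$, of degree $4\lambda$. Hence $\sum_{a\in\Sigma}\chi(x,L_a)=1$, and $\chi(\sigma'x,x)$ is odd by Theorem \ref{construction}. Thus $B'$ is not even, and Proposition \ref{invariant}(1) applies.
\end{proof}

\subsection{MMAs in dimension at least four}
\begin{thm}\label{four}
For every $d\ge4$ there is a complete Gorenstein normal local $\bC$-algebra of dimension $d$ with two MMAs that are not derived equivalent. For $d=4$ it can be taken to be an isolated singularity with a three-dimensional isolated singularity as a hypersurface section.
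\end{thm}
\begin{proof}
For $d\ge8$ this follows from Theorem \ref{eight} and Proposition \ref{known}(2). Let $4\le d\le7$, and use the notation of \S\ref{ex8}.

\step{Step 1: every $g\in G\setminus\{1\}$ has fixed space of codimension at least four.}
An element outside $H$ is non-scalar on each of the four planes spanned by a $\sigma$-orbit of variables. For $g\in H$ we may assume that $g$ has prime order. If the order is $17$ and $g(\lambda)\ne1$, then $g$ moves $u,u',v,v'$. If the order is $17$ and $g(\lambda)=1$, then $g$ moves $w,w',z,z'$. If the order is $2$, then either $g(\varepsilon)=-1$ and $g$ moves $w,w',z,z'$, or $g(f)=g(f')=-1$ and $g$ moves $u,u',v,v'$.

\step{Step 2: the section.}
As $\ell$ runs over the linear forms, the invariants $\prod_{g\in G}(g\ell)^2$ lie in $\m^2$ and have no common zero except the origin. Let $t_1,\dots,t_{8-d}$ be general linear combinations of them. By Bertini's theorem, their zero locus in $\bC^8$ has dimension $d$ and is smooth away from the origin. By Step 1, it meets the non-free locus of $G$ in dimension at most $d-4$. Hence $\oR=R/(t_1,\dots,t_{8-d})$ is Gorenstein and regular in codimension three. For $d=4$ it is an isolated singularity, and so is one further general section.

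\step{Step 3: reduction.}
The $R$-modules $S$ and $N$ are MM by Proposition \ref{known}(2). Condition (H) is automatic for $\oR$. By Theorem \ref{reduction}, $B/IB$ and $B'/IB'$ are therefore MMAs of $\oR$. By Theorem \ref{eight} and Proposition \ref{invariant}(2), they are not derived equivalent.
\end{proof}

\subsection{Problems}
The singularities in Theorem \ref{B} are not isolated, and our invariant does not involve the number of simple modules. This leaves the following questions.

\begin{ques}
Are all NCCRs of a Gorenstein normal domain of dimension four or five derived equivalent? Are all NCCRs of a Gorenstein isolated singularity derived equivalent?
\end{ques}

\begin{ques}
Do all NCCRs of a complete Gorenstein normal local domain have the same number of simple modules?
\end{ques}

\end{document}
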